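# Conormal varieties of Grassmannian Schubert varieties: square roots of the canonical sheaf, weight functions and loop models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rimányi, Tarasov and Varchenko expressed a cohomology class attached to the conormal bundle of a Grassmannian Schubert variety as a sum of weight functions. We prove a version for coherent sheaves on the conormal variety itself. Every such conormal variety has rational singularities and carries an explicit Cohen–Macaulay square root of its canonical sheaf, up to a fixed twist. This sheaf is the associated graded of the intersection cohomology Hodge module. Its K-class is both a Kazhdan–Lusztig sum of weight functions and a loop-model partition function. On Gr(k,2k), the characters of its twisted sections give the level 1 qKZ solution. This establishes, for all Schubert varieties, formulas conjectured by Knutson and Zinn-Justin and proved by them in the smooth case.

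## 1. Introduction

### 1.1 Notation

Fix $0<k<n$, and put $m=n-k$ and $d=km$. Let $X=\mathrm{Gr}(k,n)$ and
$$T^*X=\{(V,x):\operatorname{im}x\subset V\subset\ker x\},\qquad \pi(V,x)=V,\qquad \mu(V,x)=x .$$
Let $T\subset B\subset G=GL_n$ be the diagonal and upper triangular subgroups.

For a $k$-subset $I\subset[n]$, let $\bar I$ be its complement and $o_I=\langle e_i:i\in I\rangle$. The Schubert cell $S_I^\circ=Bo_I$ has closure $S_I$ and dimension $\ell(I)$. Its conormal bundle $C_I^\circ\cong\mathbb A^d$ has fibre
$$\mathfrak n_I=\langle E_{ij}: i\in I,\ j\in\bar I,\ i<j\rangle$$
over $o_I$. The closure $C_I$ of $C_I^\circ$ is the *conormal variety*. Our main object is the sheaf
$$\Sigma_I=(\pi|_{C_I})^*\omega_{S_I}\big/\text{torsion}.$$
We write $\mathcal F(c)=\mathcal F\otimes(\det\mathcal V)^{-c}$, where $\mathcal V$ is the tautological bundle.

### 1.2 Previous results

*Cohomology.* The main theorem of [RTV] writes a class $\kappa_I$, pushed forward from a resolution of $S_I$, as a sum of Yangian weight functions. The class of $C_I$ itself is determined by the irreducibility theorem of Bressler–Finkelberg–Lunts [BFL]. Formulas for it are due to Jones [J] and Mihalcea–Singh [MS].

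*K-theory.* Trigonometric weight functions represent motivic Chern classes of Schubert cells [FRW]. Kazhdan–Lusztig combinations of these classes are the classes of intersection cohomology Hodge modules [Ta, LSZZ]. These results do not describe the underlying coherent sheaves. For determinantal varieties, the Hodge filtration was found by Perlman–Raicu [PR].

*Sheaves.* For $n$ even, Knutson and Zinn-Justin [KZJ, Conjecture 1] conjectured that $C_I$ carries a rank one sheaf whose class is a loop-model partition function. For $n=2k$ they conjectured that its pushforward to a point solves the level 1 qKZ equation. They also conjectured that all its cohomology vanishes when $\mu$ drops the dimension of $C_I$. They proved these statements for smooth $S_I$.

*Singularities.* Singh [Si1] constructed a resolution of $C_I$ and found set-theoretic equations. Normality was known in special cases:

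- determinantal varieties [St];
- the cases where $C_I$ is open in an affine Schubert variety [LS];
- recently, orbits on a product of two Grassmannians [Lee].

Bender–Perrin [BP] proved normality and rational singularities for square-zero $B$-orbit closures in $\mathfrak{gl}_n$. These include the images $\mu(C_I)$.

### 1.3 Results

**Theorem A.** *For every $I$, over any algebraically closed field:*

1. *$C_I$ is normal and Cohen–Macaulay, and has a rational resolution.*
2. *$\Sigma_I$ is a maximal Cohen–Macaulay sheaf on $C_I$. It is the unique rank one reflexive sheaf whose reflexive square is $\omega_{C_I}\otimes\pi^*\omega_X$.*
3. *For $i>0$, we have $H^i(\mathcal O_{C_I}(c))=0$ if $c\ge0$, and $H^i(\Sigma_I(c))=0$ if $2c\ge n$.*

*Over $\mathbb C$, moreover:*

4. *$\Sigma_I$ is the associated graded of the Hodge filtration on the intersection cohomology right $\mathcal D$-module of $S_I$. In particular, this filtration is generated by its lowest piece $\omega_{S_I}$.*

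The remaining results are over $\mathbb C$. Let $\mathbb T=T\times\mathbb C^*$. Let $z_u$ be the character of $e_u$, and let $\mathbb C^*$ act on fibrewise linear functions by $t$. Thus the function $x_{ij}$ has weight $tz_j/z_i$. Put $q=t^{-1}$ and write $[\mathcal V]=y_1+\dots+y_k$. A class in $K_{\mathbb T}(T^*X)$ is determined by its restrictions to the fixed points $o_J$, given by the substitutions $y=z_J$.

Define $\mathcal E=\prod_{a,b}(1-qy_a/y_b)$ and, for $J=\{j_1<\dots<j_k\}$, the weight function
$$W_J=\operatorname{Sym}_{y}\prod_{a=1}^k\Big[(1-q)\frac{y_a}{z_{j_a}}\prod_{u<j_a}\Big(1-\frac{qy_a}{z_u}\Big)\prod_{u>j_a}\Big(1-\frac{y_a}{z_u}\Big)\prod_{b>a}\frac{1-qy_a/y_b}{1-y_a/y_b}\Big].$$
Here Sym is the sum over all permutations. Let $P_{J,I}(q)$ be the Kazhdan–Lusztig polynomial of $S_I$ at $o_J$.

Read the elements of $I$ as opening brackets and those of $\bar I$ as closing brackets. The matched pairs are the *chords* of $I$.

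Consider a grid with $k$ rows and $n$ columns. Fill each square $(a,u)$ with one of two tiles:

- arcs N–E and S–W, with weight $\mathsf a(y_a/z_u)$, where $\mathsf a(x)=t^{-1/2}x^{1/2}-t^{1/2}x^{-1/2}$;
- arcs N–W and S–E, with weight $\mathsf b(y_a/z_u)$, where $\mathsf b(x)=x^{-1/2}-x^{1/2}$.

Each closed loop has weight $\tau=t^{1/2}+t^{-1/2}$. Let $\mathcal Z_I$ be the total weight of the fillings with the following two properties. Every open path is bottom–left, bottom–right, bottom–top, right–top or top–top. The top–top paths are the chords of $I$. This is the model of [KZJ] reflected by $u\mapsto n+1-u$, because [KZJ] use the opposite Borel subgroup.

**Theorem B.** *For every $I$,*
$$\mathcal E\cdot[\Sigma_I]=(-t)^{\ell(I)}\sum_J P_{J,I}(t^{-1})\,W_J, \tag{B1}$$
$$[\Sigma_I]=t^{\ell(I)/2}\prod_{a,u}(y_a/z_u)^{1/2}\cdot\frac{\mathcal Z_I}{\prod_{a,b}\mathsf a(y_a/y_b)} . \tag{B2}$$

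For $n$ even, put $\sigma_I=\Sigma_I(n/2)$. Its class is
$$t^{\ell(I)/2}(z_1\cdots z_n)^{-k/2}\,\mathcal Z_I\Big/\prod_{a,b}\mathsf a(y_a/y_b),$$
which is the formula of [KZJ, Conjecture 1]. The class of $\mathcal O_{C_I}$ is given in (6) below.

The cohomological limit of (B1) computes $[C_I]$, which can differ from $\kappa_I$. For $I=\{2,3,5\}$ and $J=\{1,2,3\}$, the coefficient in [RTV] is $3$, whereas $P_{J,I}(1)=2$.

Now let $n=2k$, and call $I$ *full* if it has $k$ chords. Let $\zeta_J$ be the specialization $z_u=t^{1/2}$ for $u\in J$ and $z_u=t^{-1/2}$ otherwise. Consider the polynomials in $z$ of degree at most $k(k-1)$ that vanish whenever $z_i=tz_j=t^2z_l$ with $i<j<l$. By results of Kasatani, Pasquier and others, stated in [KZJ, Theorem 1], this space has a basis $(\Psi_I)_{I\text{ full}}$ with $\Psi_I(\zeta_J)=\delta_{IJ}\tau^{\ell(I)}$ for full $J$. The $\Psi_I$ are the components of the level 1 qKZ solution.

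**Theorem C.** *Let $n=2k$. The sheaf $\sigma_I$ has no higher cohomology. If $I$ is not full, then $H^0(\sigma_I)=0$. If $I$ is full, then $H^0(\sigma_I)$ is a Cohen–Macaulay module of dimension $k^2$ with character*
$$\operatorname{ch}H^0(\sigma_I)=\frac{t^{\ell(I)/2}(1-t)^{k(k-1)}\,\Psi_I}{\prod_{i<j}(z_i-tz_j)} .$$

**What is new.** To my knowledge, Theorems A and C and formula (B2) were known only in special cases such as those in §1.2. Formula (B1) follows from A(4) by known methods. The proof of A(1) is close in spirit to [BP].

I define $\sigma_I$ directly and do not compare it with the construction proposed in [KZJ]. Remark 6 shows that it is the only reflexive sheaf on $C_I$ with the class above.

## 2. Divisors on Singh's resolution

Fix $I=\{i_1<\dots<i_k\}$ and $\bar I=\{j_1<\dots<j_m\}$, and write $S=S_I$, $C=C_I$, $\ell=\ell(I)$. Theorem A is trivial for $\ell=0$, so in its proof we assume $\ell>0$.

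Let $w$ be the permutation $(i_1,\dots,i_k,j_1,\dots,j_m)$, and put
$$\lambda=\{(a,b):j_b<i_a\}.$$
Identify the box $(a,b)$ with the root $\epsilon_a-\epsilon_{k+b}$. Then $\lambda$ is the inversion set of $w$. We have $T^*X=G\times^P\mathfrak u$, where $P$ is the stabilizer of $o_{[k]}$ and $\mathfrak u$ is the upper right $k\times m$ block. The subspace
$$\mathfrak u_I=\{\xi\in\mathfrak u:\xi_{ab}=0\text{ for }(a,b)\in\lambda\}=\mathrm{Ad}(w^{-1})\mathfrak n_I$$
is $B$-stable.

Order the boxes so that $(a',b')$ comes no later than $(a,b)$ whenever $a'\le a$ and $b'\ge b$. The letters $s_{a+b-1}$ then form a reduced word for $w$. Let $\beta:Y\to S$ be the corresponding Bott–Samelson resolution. The $B$-modules $\mathfrak u_I\subset\mathfrak u$ give vector bundles over $Y$,
$$Z\subset\widehat Z=Y\times_XT^*X .$$
The projection $\theta:\widehat Z\to T^*X$ is projective. It maps the part of $Z$ over the open cell isomorphically onto $C^\circ$. Hence $\theta:Z\to C$ is a resolution [Si1].

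We use standard facts on Bott–Samelson varieties [BK, Chapters 2–3]. Each box $\gamma=(a,b)$ gives a boundary divisor $\partial_\gamma$. It also gives a tautological subspace $U_\gamma$ of dimension $a+b-1$, namely the subspace chosen at that letter. The $U_\gamma$ embed $Y$ in a product of Grassmannians, and $U_{k1}=V$.

Put $\partial=\sum\partial_\gamma$. The line bundle $\mathcal L_\chi$ associated with the character $-\chi$ of $B$ has divisor $\sum\langle\chi,\gamma^\vee\rangle\partial_\gamma$. Also $\omega_Y=\mathcal O(-\partial)\otimes\mathcal L_{-\rho}$. Therefore
$$K_Y=-\sum(1+k+b-a)\,\partial_{ab}.$$
The formula for $\mathcal L_\chi$, applied to initial subwords, shows that $\det U_{ab}^*$ has divisor
$$H_{ab}=\sum_{a'\le a,\ b'\ge b}\partial_{a'b'} .$$
In particular, $H=H_{k1}=\partial$ represents $\mathcal O(1)$. The divisor $A=\sum H_{ab}$ is ample, effective and supported on $\partial$. Finally, $\beta_*\mathcal O_Y=\mathcal O_S$ and $\beta_*\omega_Y=\omega_S$. We use the same symbols for divisors on $Y$ and for their pullbacks to $Z$ and $\widehat Z$.

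Define
$$\eta(u)=k+|\bar I\cap[u]|-|I\cap[u]|,\qquad \nu_{ab}=\eta(j_b)+\eta(i_a-1),\qquad g_{ab}=\max_{j_b\le u<i_a}\eta(u).$$
Counting gives $\nu_{ab}=1+2(k+b-a)+i_a-j_b$. The module $\det(\mathfrak u/\mathfrak u_I)$ has weight $\rho-w^{-1}\rho$. Hence $\omega_Z\otimes\omega_X$ is the pullback of $\omega_Y\otimes\mathcal L_{w^{-1}\rho-\rho}$, that is,
$$K_Z-nH\sim-\sum\nu_\gamma\partial_\gamma. \tag{1}$$
Introduce three divisors:
$$L^0=-\sum g_\gamma\partial_\gamma\ \ \le\ \ L^-=-\sum\lceil\nu_\gamma/2\rceil\partial_\gamma\ \ \le\ \ L^+=-\sum\lfloor\nu_\gamma/2\rfloor\partial_\gamma .$$
We will show that all three have the same direct image on $C$. The divisor $L^0$, suggested by Perrin's canonical models [Pe], controls the generators of this direct image. The dual pair $L^\pm$ controls its depth.

**Lemma 1.** *We have $L^0+(n+1)H=\sum c_{ab}H_{ab}$, where $c_{k1}>0$ and, for the other boxes,*
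$$c_{ab}=\min(g_{a+1,b},\,g_{a,b-1})-g_{ab}\ge0 .$$
*A term indexed outside the rectangle is omitted from the minimum.*

*Proof.* Put $f_{ab}=n+1-g_{ab}>0$, and put $f=0$ outside the rectangle. Inclusion–exclusion gives
$$c_{ab}=f_{ab}-f_{a+1,b}-f_{a,b-1}+f_{a+1,b-1}.$$
The intervals defining $g_{a+1,b}$ and $g_{a,b-1}$ both contain $[j_b,i_a)$. When both exist, their union defines $g_{a+1,b-1}$, which is therefore the larger of the two values. The formula follows. ∎

Let $\varphi$ be the morphism from $Y$ to a product of Grassmannians that records the $U_{ab}$ with $c_{ab}>0$. It records $V$, and $\mathcal O(L^0)$ is a pullback under $\varphi$.

**Lemma 2.** *Let $\gamma=(a,b)\in\lambda$.*

1. *If $i_a>j_b+1$, then $\varphi$ contracts $\partial_\gamma\subset Y$.*
2. *If $2g_\gamma>\nu_\gamma$, then $(\varphi,\theta)$ contracts $\partial_\gamma\subset Z$.*

*Proof.* Write $i=i_a$ and $j=j_b$. Taking annihilators and reversing the basis replaces $I$ by $\{n+1-u:u\in\bar I\}$ and $\eta(u)$ by $\eta(n-u)$. This symmetry respects all our constructions and exchanges the two ends of $[j,i-1]$. We may therefore assume that $g_\gamma=\eta(r)$ for some $j<r<i$. In case (2) we may also assume $\eta(r)>\eta(j)$. Since $\eta(r)\ge\eta(r-1)$, we have $r=j_{b_1}$ for some $b_1>b$.

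Omitting the letter $\gamma$ gives a word for $(i\,j)w$. This word is reduced, because no entry of $w$ placed between $i$ and $j$ has a value between them. So the corresponding $T$-fixed point $p\in Y$ has a dense $B$-orbit in $\partial_\gamma$. At $p$,
$$U_{a'b'}=\langle e_{i_1},\dots,e_{i_{a'}},e_{j_1},\dots,e_{j_{b'-1}}\rangle,$$
except that $e_i$ is replaced by $e_j$ when $a'\ge a$ and $b'\le b$.

(1) Let $\Pi=\langle e_{j_{b+1}},\dots,e_{j_{b_1}}\rangle$. Choose $0\ne e\in\Pi$, and put $u_s=1+s\,e\otimes e_i^*\in B$. This one-parameter group moves $U_{a,b+1}$.

It can move $U_{a'b'}$ only if that space contains $e_i$ but not $\Pi$. This forces $a'\ge a$ and $b<b'\le b_1$. For such a box, $r\in[j_{b'},i_{a'})$ and $\eta\le\eta(r)$ on $[j_{b'-1},j_{b'})$. Thus $g_{a',b'-1}=g_{a'b'}$, and so $c_{a'b'}=0$. Hence $\varphi$ contracts the nonconstant curve $s\mapsto u_sp$ in $\partial_\gamma$. Translating by $B$ proves (1).

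(2) The fibre of $Z$ at $p$ is $Z_p=\mathrm{Ad}((i\,j))\mathfrak n_I$. Any $x\in Z_p$ maps $\Pi$ into $\langle e_u:u\in I,\ u<r\rangle$. Moreover,
$$\dim\Pi-|I\cap(j,r)|=\eta(r)-\eta(j)>0.$$
So we can choose $e\neq0$ in $\Pi$ with $xe\in\langle e_u:u\in I,\ u<j\rangle$. Since $e_i^*x=0$,
$$u_s^{-1}xu_s=x+s\,(xe)\otimes e_i^*\in Z_p .$$
Thus $s\mapsto(u_sp,x)$ is a curve in $\partial_\gamma\subset Z$ through $(p,x)$, and $(\varphi,\theta)$ contracts it. Translating by $B$ proves (2). ∎

The divisors $L^\pm-L^0$ are effective and supported on the boxes of Lemma 2(2). Also $g_{ab}\ge\eta(j_b)\ge1+k+b-a$, with equality throughout if $i_a=j_b+1$. So $K_Y-L^0$ is effective and supported on the boxes of Lemma 2(1).

For a proper birational morphism of normal varieties and an effective exceptional divisor $D$, the direct image of $\mathcal O(D)$ is $\mathcal O$. Apply this to the Stein factorizations of $\varphi$ and $(\varphi,\theta)$. The projection formula gives
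$$\beta_*\mathcal O_Y(L^0)\cong\omega_S,\qquad \theta_*\mathcal O_Z(L^0)=\theta_*\mathcal O_Z(L^-)=\theta_*\mathcal O_Z(L^+). \tag{2}$$

## 3. Frobenius splitting and vanishing

The next lemma is an explicit instance of Mathieu's induction of canonical splittings [BK, §4.1]. Splittings of matrix spaces of this kind are used in [Kn] and [BP].

**Lemma 3.** *In characteristic $p>0$, each of $\widehat Z$ and $Z$ is split by the $(p-1)$st power of an anticanonical section vanishing on $\partial$. The splitting of $\widehat Z$ is compatible with $Z$.*

*Proof.* **The fibre.** Cut each diagonal $\{b-a=\text{const}\}$ of the rectangle into maximal runs of consecutive cells outside $\lambda$. For $\xi\in\mathfrak u_I$, let $F_I(\xi)$ be the product of the solid minors having these runs as main diagonals. Write $F$ for the polynomial on $\mathfrak u$ obtained when $\lambda=\emptyset$.

The polynomial $F$ is homogeneous. For a diagonal term order, its initial term is the product of all the variables. Therefore $(F/d\xi)^{p-1}$ splits $\mathfrak u$ [BK, §1.3].

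Suppose the diagram of $I'$ is that of $I$ with one box $(a,b)$ added. On $\mathfrak u_I$, the minor whose diagonal contains $(a,b)$ is block triangular, with $\xi_{ab}$ as a $1\times1$ block. Hence $\xi_{ab}$ divides $F_I$, and
$$(F_I/\xi_{ab})|_{\xi_{ab}=0}=F_{I'}.$$
By induction, every $\mathfrak u_I$ is compatibly split, with induced splitting $(F_I/d\xi)^{p-1}$.

The section $F/d\xi$ is $T$-invariant. We also claim that, for each simple root subgroup $x_\alpha(s)$, the polynomial $F(x_\alpha(s)\xi)$ has degree at most one in $s$. Adding a multiple of row $a+1$ to row $a$ changes only the minor whose diagonal ends at $(a,m)$. Adding a multiple of column $b$ to column $b+1$ changes only the minor whose diagonal starts at $(1,b+1)$. The remaining simple root subgroup acts trivially. This proves the claim.

**Extension over $G/B$.** Let $D^-$ be the sum of the opposite Schubert divisors. Its complement is the big cell $U^-$, over which $G\times^B\mathfrak u=U^-\times\mathfrak u$. In this trivialization, $F/d\xi$ defines a rational section $\phi$ of the relative anticanonical bundle.

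Let $U^-_{(\alpha)}$ be the unipotent radical of the opposite minimal parabolic of $\alpha$. The corresponding component of $D^-$ is $\{c=0\}$ in the chart
$$(u,c)\mapsto u\begin{pmatrix}c&-1\\1&0\end{pmatrix}_{\!\alpha}B,\qquad u\in U^-_{(\alpha)} .$$
The displayed matrix equals $x_{-\alpha}(1/c)\,\alpha^\vee(c)\,x_\alpha(-1/c)$. So in this chart $\phi=F(x_\alpha(-1/c)\xi)/d\xi$, which has at most a simple pole. Thus the poles of $\phi$ are bounded by $D^-$.

**The splitting.** Let $s_Y$ be the anticanonical section of $Y$ with divisor $\partial+D^-|_Y$. Suitably scaled, $s_Y^{p-1}$ splits $Y$ (Mehta–Ramanathan; see the proof of [BK, Theorem 2.2.3]). The product $s_Y\phi$ is a regular anticanonical section of $\widehat Z$ vanishing on $\partial$.

On $(Y\setminus D^-)\times\mathfrak u$, its $(p-1)$st power is a product of splittings and is compatible with $Z$. This open set meets the irreducible variety $Z$, so both properties hold globally.

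The induced splitting of $Z$ is the $(p-1)$st power of the rational section $s_YF_I/d\xi$. That section is regular because its power is regular. It vanishes on $\partial$ because no $\partial_\gamma$ lies over $D^-$. ∎

Let $\mathcal I$ be the ideal sheaf of $Z$ in $\widehat Z$.

**Proposition 4.** *In any characteristic, the following groups vanish for $i>0$:*

1. *$H^i(Z,L)$ and $H^i(\widehat Z,\mathcal I(L))$, for $L$ a nonnegative combination of the $H_\gamma$;*
2. *$H^i(Z,L^++cH)$, for $2c\ge n$;*
3. *$H^i(Z,L^-+cH)$, for $2c>n$;*
4. *$H^i(Z,K_Z+cH)$, for $c>0$.*

*Proof.* Each group is graded by fibre degree. Each graded piece is the cohomology of a vector bundle on $Y$ defined over $\mathbb Z$. By semicontinuity we may assume that the characteristic is $p>0$.

Let $\partial+\Delta$ be the divisor of the section on $Z$ in Lemma 3, and let $Q$ be a power of $p$. Suppose
$$0\le D\le(Q-1)(\partial+\Delta). \tag{3}$$
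Then the iterated splitting gives an injection $H^i(Z,L)\hookrightarrow H^i(Z,QL+D)$ for every divisor $L$ [BK, §1.4]. Likewise $H^i(\mathcal I(L))$ injects into $H^i(\mathcal I(QL+D))$ for $0\le D\le(Q-1)\partial$. This holds because $Z$ is compatibly split and is not contained in $\partial$.

Both $Z$ and $\widehat Z$ are projective over the affine space $\mathfrak{gl}_n$. We use the following form of Serre vanishing. If $\mathcal F$ is coherent and $L'$ is globally generated, then for $M\gg0$, and then $r\gg0$,
$$H^i(\mathcal F(MA+rL'))=0\qquad(i>0). \tag{4}$$
Indeed, first choose $M$ to kill the higher direct images under the morphism given by $L'$ and $\mu$. Then apply Serre vanishing on the target.

For (1), take $D=MA$.

For the other cases, fix $M$ large, and fix $M'$ larger than every coefficient of $MA$. Write $Q=2r+\delta$ with $\delta\in\{0,1\}$, and put $\varepsilon=L^+-L^-$, so that $0\le\varepsilon\le\partial$. By equation (1),
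$$2L^\pm\sim-\partial-\Delta-nH\pm\varepsilon.$$
Choose $D$ as follows.

| $L$ | $D$ | class of $QL+D$ |
|---|---|---|
| $L^++cH$ | $r(\Delta+\partial-\varepsilon)+MA$ | $\delta L+MA+r(2c-n)H$ |
| $L^-+cH$ | $r(\Delta+\partial+\varepsilon)+MA-M'\partial$ | $\delta L+MA+(r(2c-n)-M')H$ |
| $K_Z+cH$ | $(Q-1)(\Delta+\partial)+MA-M'\partial$ | $K_Z+MA+(Qc-M')H$ |

For $Q\gg0$, each $D$ satisfies (3), and (4) applies to the last column. ∎

## 4. Proof of Theorem A

**Parts (1)–(3).** The bundle $\mathcal O(1)$ is ample on $T^*X$. Apply Proposition 4 after twisting by $cH$ with $c\gg0$, and use Lemma 1. We find that $R^i\theta_*$ vanishes for $i>0$ on
$$\mathcal O_Z,\qquad \omega_Z,\qquad \mathcal O_Z(L^\pm),\qquad \mathcal I,\qquad \mathcal I(L^0).$$
Flat base change gives $\theta_*\mathcal O_{\widehat Z}(L)=\pi^*\beta_*\mathcal O_Y(L)$. The last two vanishings and (2) therefore give surjections
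$$\pi^*\mathcal O_S\twoheadrightarrow\theta_*\mathcal O_Z,\qquad \pi^*\omega_S\twoheadrightarrow\theta_*\mathcal O_Z(L^0).$$

The first surjection shows that $\theta_*\mathcal O_Z=\mathcal O_C$. So $C$ is normal and $\theta$ is a rational resolution. In particular $C$ is Cohen–Macaulay [BK, §3.4].

The target of the second surjection is torsion free of rank one on $C$, so it is $\Sigma_I$. By (2),
$$R\theta_*\mathcal O_Z(L^+)\cong\Sigma_I\cong R\theta_*\mathcal O_Z(L^-).$$
Part (3) now follows from Proposition 4. Since $L^++L^-\sim K_Z-nH$, Grothendieck duality gives
$$R\mathcal Hom(\Sigma_I,\ \omega_C\otimes\pi^*\omega_X)\cong\Sigma_I . \tag{5}$$
Hence $\Sigma_I$ is maximal Cohen–Macaulay, and therefore reflexive. Its reflexive square is $\omega_C\otimes\pi^*\omega_X$.

The open set $C^\circ$ is an affine space. Thus $\mathrm{Cl}(C)$ is freely generated by the divisorial components of $C\setminus C^\circ$, and the square root is unique.

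**Part (4).** Let $\mathcal G$ be the associated graded sheaf in A(4), graded so that its lowest piece has degree $0$. We use three known results.

- The characteristic cycle of the intersection cohomology module of $S$ is $[C]$ [BFL].
- The sheaf $\mathcal G$ is Cohen–Macaulay of dimension $d$. The polarization gives $\mathcal G\cong\mathcal Ext^d_{T^*X}(\mathcal G,\pi^*\omega_X)$ [Sa, §2.4, 5.1.13, §5.2].
- There is a $B$-equivariant small resolution $f:\widehat S\to S$, with $\widehat S$ closed in a product of Grassmannians [Z].

The first two facts make $\mathcal G$ a rank one maximal Cohen–Macaulay $\mathcal O_C$-module. Since $\omega_{T^*X}$ is trivial, its reflexive square is $\omega_C\otimes\pi^*\omega_X$.

By smallness, the Hodge module is the direct image of $\omega_{\widehat S}$. Strictness [Sa, Théorème 1] and Laumon's formula [La] then describe $\mathcal G$. It is the derived direct image of the $\mathbb T$-equivariant Koszul complex on $\widehat S\times_XT^*X$ whose term in degree $-j$ is
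$$t^j\,\omega_{\widehat S}\otimes\Lambda^jT_{\widehat S}=t^j\,\Omega_{\widehat S}^{\ell-j}.$$
In particular, the part of $\mathcal G$ of fibre degree $0$ is $f_*\omega_{\widehat S}=\omega_S$.

We obtain an equivariant inclusion $\Sigma_I\subset\mathcal G$, which is an equality on $C^\circ$. So $\mathcal G=\Sigma_I(D)$ for a Weil divisor $D$ supported outside $C^\circ$. Comparing squares gives $2D\sim0$, so $D=0$. ∎

**The structure sheaf.** Let $s_i$ exchange $z_i$ and $z_{i+1}$, and put $D_i\psi=(1+s_i)\frac{\psi}{1-z_i/z_{i+1}}$. Let $P_i$ be the minimal parabolic subgroup. By localization on $P_i/B$, the operator $D_i$ computes induction from $B$ to $P_i$ followed by pushforward. Since $R\theta_*\mathcal O_Z=\mathcal O_C$, for a reduced word $w=s_{r_1}\cdots s_{r_\ell}$ we get
$$[\mathcal O_{C_I}]=D_{r_1}\cdots D_{r_\ell}\Big(\prod_{a\le k<u}(1-y_a/z_u)\prod_{(a,b)\in\lambda}(1-tz_{k+b}/z_a)\Big). \tag{6}$$

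**Corollary 5.** *Let $\Omega\subset GL_n(\mathbb C)/B$ be a covexillary Schubert variety. Its conormal variety is normal with rational singularities. The Hodge filtration of its intersection cohomology module is generated by the lowest piece.*

*Proof.* We use the graph embedding, as in [Si2]. The preimage of $\Omega$ in $GL_n$ is given by conditions $\dim(g\mathbb C^{a_s}\cap\mathbb C^{b_s})\ge r_s$, with both $(a_s)$ and $(b_s)$ weakly increasing. Under the open embedding $g\mapsto\operatorname{graph}(g)\in\mathrm{Gr}(n,2n)$, these become Schubert conditions for the chain $\mathbb C^{a_s}\oplus\mathbb C^{b_s}$. All the assertions are local in the smooth topology. ∎

## 5. Weight functions: proof of (B1)

The equivariant motivic Chern class [FRW, AMSS] assigns a class $mC(f)$ to each $T$-equivariant morphism $f$ to $X$. It is additive and multiplicative, and commutes with proper pushforward. For a smooth projective source it equals $f_*\sum_p(-q)^p[\Omega^p]$. The Koszul complex of §4 therefore gives
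$$[\Sigma_I]=(-t)^{\ell(I)}\,mC(\widehat S\to X).$$

Put $\mathsf m_J=mC(S_J^\circ\to X)$. There is a $T$-equivariant isomorphism $f^{-1}(S_J^\circ)\cong S_J^\circ\times f^{-1}(o_J)$. This set is also a union of Białynicki-Birula cells of $\widehat S$. A cell of dimension $r$ has class $q^r$ over a point. So the class of $f^{-1}(o_J)$ over a point is its Poincaré polynomial in $q$, which is $P_{J,I}(q)$ by smallness. Hence
$$[\Sigma_I]=(-t)^{\ell(I)}\sum_JP_{J,I}(q)\,\mathsf m_J. \tag{7}$$

It remains to check the identity $W_J=\mathcal E\,\mathsf m_J$ of [FRW] in our conventions. Put
$$\mathsf h_i\psi=(1+s_i)\Big(\frac{1-qz_i/z_{i+1}}{1-z_i/z_{i+1}}\,\psi\Big).$$
By localization on $P_i/B$, this operator computes the effect of $P_i\times^B(-)$ on motivic Chern classes (see [MNS]). If $i\in J$ and $i+1\notin J$, then $P_i\times^BS_J^\circ=S_J^\circ\sqcup S_{s_iJ}^\circ$. So the $\mathsf m_J$ are determined by
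$$\mathsf m_{[k]}=\prod_{a\le k<u}(1-y_a/z_u),\qquad \mathsf h_i\mathsf m_J=\mathsf m_J+\mathsf m_{s_iJ}\quad(i\in J,\ i+1\notin J). \tag{8}$$

A term of $W_{[k]}$ is nonzero at a fixed point only if its $a$th variable equals $z_a$ for all $a$. Its value is then that of $\mathcal E\,\mathsf m_{[k]}$. For the recursion, only one factor in each term of $W_J$ fails to be symmetric in $z_i,z_{i+1}$. For that factor,
$$\mathsf h_i\Big[\frac y{z_i}\Big(1-\frac y{z_{i+1}}\Big)\Big]=\frac y{z_i}\Big(1-\frac y{z_{i+1}}\Big)+\frac y{z_{i+1}}\Big(1-\frac{qy}{z_i}\Big).$$
Thus $W_J=\mathcal E\,\mathsf m_J$, and (B1) follows from (7). ∎

**Remark 6 (the class determines the sheaf).** Let $\mathcal F$ be an equivariant rank one reflexive sheaf on $C$ with $[\mathcal F]=[\Sigma_I]$. Restriction to $o_I$ shows that the two sheaves are equivariantly isomorphic on the affine space $C^\circ$. So $\mathcal F=\Sigma_I(D)$ with $D$ supported outside $C^\circ$. The leading term of the difference of Chern characters is $[D]\in H^*_{\mathbb T}(T^*X)$, so $[D]=0$.

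Each boundary divisor is the image of some $\partial_{ab}$. It projects onto $S_J$, where $J=(I\setminus\{i_a\})\cup\{j_b\}$, and these sets $J$ are distinct. Over $S_J^\circ$ it is the product of the cell and a cone, so its class is nonzero at $o_J$. By triangularity these classes are linearly independent. Hence $D=0$ and $\mathcal F\cong\Sigma_I$.

## 6. The loop model: proof of (B2)

Knutson and Zinn-Justin point out that the six-vertex and loop bases are related by Kazhdan–Lusztig polynomials. We use this relation, after computing $\mathcal Z_I$ at the fixed points.

Put $v=q^{1/2}$ and $\bar{\mathsf a}(x)=x^{1/2}\mathsf a(x)=vx-v^{-1}$. Let $\Lambda_I$ be the right side of (B2) without the factor $t^{\ell(I)/2}$. We must show that $[\Sigma_I]=v^{-\ell(I)}\Lambda_I$ at every fixed point.

**Step 1: restriction to a fixed point.** In the Temperley–Lieb algebra with loop value $\tau$ and generators $\mathsf e_i$, set
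$$R_i(x)=1+\frac{\mathsf b(x)}{\mathsf a(x)}\mathsf e_i=1-v\frac{1-x}{1-qx}\mathsf e_i .$$
These elements satisfy the Yang–Baxter equation, together with $R_i(x)R_i(1/x)=1$ and $R_i(1)=1$.

Assign $R_i(u_{i+1}/u_i)$ to the exchange of the entries $u_i,u_{i+1}$ of a sequence of variables. Composition then assigns an element $R(\mathbf u\to\mathbf u')$ to each rearrangement. It depends only on the two sequences, even when entries repeat. Indeed, a transposition of equal entries is conjugate to an adjacent one, which contributes $R_i(1)=1$.

Regard a filling of the grid as a diagram on $n+k$ strands. Its inputs are the bottom points followed by the right points. Its outputs are the left points followed by the top points. Side points are listed from the bottom up. The first tile is then the identity and the second is a generator. So the weighted sum of all fillings is
$$\prod_{a,u}\mathsf a(y_a/z_u)\cdot R\big((z,y)\to(y,z)\big).$$

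In a filling counted by $\mathcal Z_I$, planarity forces the left points to join the first $k$ bottom points. Its diagram is therefore $1_k\otimes d_I$. Here $d_I$ is the unique diagram on $n$ strands with these two properties:

- its cups are the chords of $I$;
- each cap joins one of the first $m$ inputs to one of the last $k$.

Every diagram with the second property is $d_I$ for a unique $I$.

Now set $y=z_J$, and factor the rearrangement as
$$(z,z_J)\to(z_J,z_{\bar J},z_J)\to(z_J,z).$$
The first arrow acts on the $n$ bottom strands. It is the identity plus diagrams with a bottom–bottom cap, and those do not contribute. The second arrow is $1_k\otimes R_J$, where $R_J=R((z_{\bar J},z_J)\to z)$. If $r_{IJ}$ denotes the coefficient of $d_I$ in $R_J$, then
$$\Lambda_I|_J=r_{IJ}\prod_{i\in J,\ j\notin J}\bar{\mathsf a}(z_i/z_j). \tag{9}$$

**Step 2: orienting the paths.** Let $(\mathbb C^2)^{\otimes n}$ have the basis $|K\rangle$, where subsets $K\subset[n]$ are written as $0/1$ words. Diagrams act as follows. A cup creates $|10\rangle+v^{-1}|01\rangle$. A cap sends $|01\rangle$ to $1$, $|10\rangle$ to $v$, and $|00\rangle,|11\rangle$ to $0$.

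Put $\mathbf v=|0^m1^k\rangle$. Diagrams other than the $d_I$ kill $\mathbf v$, and
$$d_I\mathbf v=\sum_{I\to K}v^{-c(I,K)}|K\rangle .$$
Here $I\to K$ means that $K$ arises from $I$ by replacing the left ends of $c(I,K)\ge0$ chords by their right ends. Define
$$\psi=\sum_I\Lambda_I\,d_I\mathbf v=\sum_K\psi_K|K\rangle,\qquad \psi_K=\sum_{I\to K}v^{-c(I,K)}\Lambda_I . \tag{10}$$
By (9), $\psi|_J=\prod_{i\in J,j\notin J}\bar{\mathsf a}(z_i/z_j)\cdot R_J\mathbf v$. This does not depend on the order within $J$ or $\bar J$, since $R_i(x)\mathbf v=\mathbf v$ for $i\ne m$.

We have $(s_i\psi)|_J=s_i(\psi|_{s_iJ})$. Hence $s_i\psi=R_i(z_{i+1}/z_i)\psi$. Substituting in the definition of $\mathsf h_i$ gives
$$\mathsf h_i\psi=(1+q-v\mathsf e_i)\psi.$$
For $i\in K$ and $i+1\notin K$, the coefficient of $|K\rangle$ reads
$$\mathsf h_i\psi_K=\psi_K-v\,\psi_{s_iK}.$$

Next, with $J$ and $\bar J$ in increasing order, $R_J$ is a product of $d-\ell(J)$ factors. Each factor changes $\ell$ by at most one, and $\mathbf v$ has $\ell=d$. So $\psi_{[k]}|_J=0$ unless $J=[k]$. For $J=[k]$, every factor must exchange a $0$ and a $1$. This gives $\psi_{[k]}|_{[k]}=\prod_{i\le k<j}(1-z_i/z_j)$.

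Thus the elements $(-v)^{\ell(K)}\psi_K$ satisfy (8). Consequently
$$(-v)^{\ell(K)}\psi_K=\mathsf m_K.$$

**Step 3: inversion.** The inversion formula for Grassmannian Kazhdan–Lusztig polynomials ([BS, §5]; see also [Br, SZJ]) states that the unitriangular system (10) has the inverse
$$\Lambda_I=\sum_K(-v)^{\ell(K)-\ell(I)}P_{K,I}(v^2)\,\psi_K .$$
So $\Lambda_I=(-v)^{-\ell(I)}\sum_KP_{K,I}(q)\mathsf m_K$. By (7), $[\Sigma_I]=v^{-\ell(I)}\Lambda_I$. ∎

## 7. Proof of Theorem C

Let $n=2k$, and let $\mathfrak n$ be the space of strictly upper triangular matrices. The map $\mu:C_I\to\mathfrak n$ is proper, so $\Gamma_I=H^0(\sigma_I)$ is a finite $\mathbb C[\mathfrak n]$-module. Higher cohomology vanishes by A(3).

By (5), $R\mathcal Hom(\sigma_I,\omega_{C_I})\cong\sigma_I$. Duality for $\mu$ gives
$$R\mathrm{Hom}(\Gamma_I,\omega_{\mathfrak n})[\dim\mathfrak n]\cong\Gamma_I[d].$$
So $\Gamma_I$ is either zero or Cohen–Macaulay of dimension $d=k^2$.

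**The non-full case.** Some initial segment of $[n]$ contains more elements of $\bar I$ than of $I$. Hence every $x\in\mathfrak n_I$ has rank less than $k$. The square-zero orbit of rank $r$ meets $\mathfrak n$ in half its dimension, namely $r(2k-r)$ (Spaltenstein, Steinberg). This is less than $k^2$ for $r<k$. Thus $\Gamma_I=0$.

**Polynomiality.** Now let $I$ be full, and put $\ell=\ell(I)$. The class of $\Gamma_I$ in $K_{\mathbb T}(\mathfrak n)$ is the Laurent polynomial
$$\mathcal K_I=\prod_{i<j}(1-tz_j/z_i)\cdot\operatorname{ch}\Gamma_I.$$
Put
$$\Phi_I=\Big(\prod_{i<j}z_i\Big)\mathcal K_I=\prod_{i<j}(z_i-tz_j)\cdot\operatorname{ch}\Gamma_I.$$
The cotangent weights of $T^*X$ at $o_J$ are $z_i/z_j$ and $tz_j/z_i$, for $i\in J$ and $j\notin J$. Localization, (B2) and (9) give
$$\operatorname{ch}\Gamma_I=t^{(\ell-k^2)/2}\sum_J\frac{r_{IJ}}{\prod_{i\in J,\,j\notin J}(z_j-z_i)} .$$
Since $R_i(x)$ is regular at $x=0$ and $x=\infty$, no $r_{IJ}$ has a pole along $z_u=0$. So $\Phi_I$ is a polynomial in $z$, homogeneous of degree $\binom{2k}2-k^2=k(k-1)$.

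**The wheel condition.** Suppose $g\in\mathbb T$ fixes $x\in\mathfrak n$. Restricting an equivariant free resolution to $x$ gives
$$\mathcal K_I(g)=\sum_r(-1)^r\operatorname{tr}\big(g\mid\operatorname{Tor}_r(\Gamma_I,\mathbb C_x)\big). \tag{11}$$
If $z_i=tz_j=t^2z_l$ with $i<j<l$, then $g$ fixes $x=E_{ij}+E_{jl}$. Since $x^2\ne0$, this point lies outside the support of $\Gamma_I$. So $\Phi_I(g)=0$.

**The values at $\zeta_J$.** Let $J$ be full, and let $x\in\mathfrak n_J$ be general. Then $\zeta_J$ fixes $x$, and $x$ has rank $k$. So $\mu^{-1}(x)$ is the single point $(o_J,x)$. For $I\ne J$, the set $C_I\cap C_J^\circ$ is a proper closed $B$-stable subset of $C_J^\circ$, so it misses this point. By (11), $\Phi_I(\zeta_J)=0$.

For $I=J$, the map $\mu$ is a closed immersion over a neighbourhood of $x$. There $\Gamma_I$ is a line bundle on a smooth subvariety. The eigenvalues of $\zeta_I$ are as follows.

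- On $\mathfrak n^*$ they are $1,t,t^2$, with multiplicities $k^2-\ell$, $k(k-1)$, $\ell$.
- On the cotangent space of $C_I$ they are $1,t$, with multiplicities $k^2-\ell$, $\ell$.
- On the fibre of $\sigma_I$ the eigenvalue is $t^{\ell-k^2/2}$.

Also $\prod_{i<j}z_i=t^{k^2/2-\ell}$ at $\zeta_I$. The Koszul resolution in (11) now gives
$$\Phi_I(\zeta_I)=(1-t)^{k(k-1)-\ell}(1-t^2)^\ell=t^{\ell/2}(1-t)^{k(k-1)}\tau^\ell .$$
By the characterization of $\Psi_I$ in §1.3, $\Phi_I=t^{\ell/2}(1-t)^{k(k-1)}\Psi_I$. ∎
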